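\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Li}{\mathcal L}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Tb}{\overline{\mathrm{Teich}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\im}{Im}

\title{The Severi problem for toric surfaces with prescribed tangency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible components of the Severi varieties of complex toric surfaces, for all polarizations, all genera, and all tangency profiles with the toric boundary. Away from an explicit family of polygons of width two, a component is determined by a sublattice and a Weil pairing, and we find which pairs occur. For the exceptional family, one further invariant completes the classification. A component degenerates to the rational curves of the same profile exactly when its Weil pairing is trivial. In the special case of transverse curves, the lower bounds of Lang and Tyomkin are replaced by an exact count.
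\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Severi variety parametrizes the integral curves of given geometric genus in a linear system on a surface, and the Severi problem asks for its irreducible components. For the complex plane there is only one, by a theorem of Harris \cite{Ha}. Irreducibility also holds for Hirzebruch surfaces \cite{Ty07}. Christ, He, and Tyomkin proved it, in any characteristic, for the toric surfaces of a large class of $h$-transverse polygons \cite{CHT22,CHT23,CHT25}.

For general toric surfaces it fails \cite{Ty14,La}. Lang and Tyomkin \cite{LT} bounded the number of components from below by a number of sublattices. They improved this bound for the polygons they call kites, and showed that for kites it is attained in genus one. We also know of a preprint of Barash and Tyomkin on transverse curves of genus one, which we have not been able to consult, and we claim no priority for that case.

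Degeneration arguments lead to a much larger class of Severi varieties, in which the orders of contact with a divisor are prescribed \cite{CH}. For the toric boundary, these are torus bundles over open subsets of double double ramification loci. Blomme, Carocci, and Urundolil Kumaran \cite{BCU} observed that such loci split according to a Weil pairing, which they call the correlator. In this paper we determine the irreducible components of all these Severi varieties.

\subsection{The main results}
Let $\Delta\subset\R^2$ be a convex lattice polygon, and $(X,\Li)$ its polarized toric surface. A \emph{tangency profile} is a subset $B\subseteq\partial\Delta\cap\Z^2$ containing the vertices. We assume that $0\in B$. The set $B$ cuts $\partial\Delta$ into $k=|B|$ segments, with counterclockwise vectors $m_1,\dots,m_k$.

The \emph{Severi variety} $V_{g,B}\subset|\Li|\times X^k$ parametrizes the integral curves $C$ of geometric genus $g$ that avoid the zero-dimensional orbits and meet the boundary $\partial X$ in $k$ distinct numbered unibranch points. The $i$-th point lies on the divisor of the side containing the $i$-th segment, and its contact order is the lattice length of $m_i$.

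Let $F$ be the normalization of $C\setminus\partial X$. Its map to the torus induces $\rho\colon H_1(F,\Z)\to\Z^2$. We rotate the target by a right angle, so that a loop around the $i$-th puncture goes to $m_i$. The \emph{lattice} of $C$ is the image $L$ of $\rho$. It contains $B$. Let $d_L$ be the largest integer with $B\subset d_LL$. The \emph{correlator} of $C$ is
\[
\theta=\sum_{i=1}^g\det\nolimits_L\big(\rho(\xi_i),\rho(\eta_i)\big)\in\Z/d_L,
\]
where $\xi_i,\eta_i$ are cycles on $F$ forming a symplectic basis of the closed surface, and $\det_L$ is taken in a positive basis of $L$. Set $\delta_L:=|\Delta^\circ\cap L|-g$.

We call $L$ \emph{exceptional} if, in suitable affine coordinates $L\cong\Z^2$, the polygon lies in the strip $|y|\le1$ and all points of $B$ with $y\ne0$ have even abscissa. In this case $\epsilon_L\in\{0,1,2\}$ denotes the number of endpoints of $\Delta\cap\{y=0\}$ that are not in $B$.

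\begin{theorem}\label{thm:general}
Let $g\ge1$. A sublattice $L\subseteq\Z^2$ is the lattice of an irreducible component of $V_{g,B}$ if and only if $B\subset L$ and $\delta_L\ge0$. In this case the correlator is a bijection from the set of components with lattice $L$ onto
\begin{enumerate}
\item $(\Z/d_L)^\times$, if $g=1$;
\item $\Z/d_L$, if $g\ge2$ and $L$ is not exceptional.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exc}
Let $g\ge2$, and let $L\supset B$ be exceptional with $\delta_L\ge0$. The number of irreducible components of $V_{g,B}$ with lattice $L$ is
\[
\begin{cases}
\#\{0\le\kappa\le\min(g,\delta_L)\mid\kappa\equiv\delta_L\bmod2\}&\text{if }\epsilon_L=0,\\
\min(g,\ \delta_L+1)&\text{if }\epsilon_L=1,\\
\min(2g-1,\ 2\delta_L+2)&\text{if }\epsilon_L=2.
\end{cases}
\]
They are distinguished by the branch partition of \S\ref{sec:branch}, taken with respect to $L$.
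\end{theorem}

\begin{theorem}\label{thm:closure}
Every irreducible component of $V_{g,B}$ has dimension $g+k-1$. Its general curve is nodal, and is smooth along $\partial X$. Its closure contains the irreducible variety $V_{0,B}$ if and only if its correlator is zero.
\end{theorem}

The invariants do not depend on the numbering of the contact points, so the same classification holds for unnumbered curves.

\subsection{Discussion}
For $B=\partial\Delta\cap\Z^2$ one gets the components of the usual Severi variety. Then $d_L=1$, and for $g\ge2$ the lattice $L$ is exceptional exactly when $\Delta$ is a kite with respect to $L$, with $\epsilon_L=0$. So the bound of \cite[Theorem~1]{LT} is an equality unless $\Delta$ is a kite for one of the lattices it counts. The bound for kites in \cite[Theorem~2]{LT}, expected there to be sharp, can be strict. For the triangle with vertices $(\pm1,0),(0,10)$ and $g=2$ it equals $2$, while there are $3$ components. Theorem~\ref{thm:closure} also answers the degeneration question of \cite[\S1.2]{LT}.

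Tangency creates components with no transverse counterpart. For instance, the plane quartics of genus one having the three coordinate lines as hyperflex lines form $8$ components, and only $3$ of them contain $V_{0,B}$ in their closure. Thus the classical method of degenerating to rational curves cannot prove Theorem~\ref{thm:general}.

We do not treat positive characteristic, or Severi varieties in which the positions of the contact points are fixed.

\subsection{The idea of the proofs}
We first show that every component has a tropical limit dual to a triangulation of $\Delta$, by maximizing the area of a flat surface attached to a tropical curve. Such a limit is encoded by a \emph{state}: $g$ interior lattice points, each carrying an integral vector. Deformations of pieces of genus at most one give three moves on states that preserve the component. These moves lower the genus to two, and an induction on the genus then gives normal forms.

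Several ingredients come from earlier work. The lattice, the partition of the nodes for kites, and the use of modular curves in genus one are from \cite{LT}. The correlator is the topological form of the pairing in \cite{BCU}. Following a component across tropical walls is the method of \cite{CHT25}, and our analysis of generic tropical curves and of walls adapts \cite{Mi,GM}. The doubled polygon is the familiar model of a Harnack curve, cf.\ \cite{CL}. The local picture of the nodes along a multiple edge goes back to \cite{CH,Sh}.

\section{Preliminaries, notation, and conventions}

\subsection{Lattice polygons}\label{sec:pol}
Set $I:=\Delta^\circ\cap\Z^2$. For a finite set $Y$, let $\gen Y$ be the group generated by the differences of its points. For a triangle $P$, the notations $\gen P$ and $\gen{P,s}$ refer to its vertices. \emph{Height} means lattice distance from a line. We use two elementary facts about a lattice triangle $P$ with a vertex $a$.
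\begin{itemize}
\item[(F1)] Up to sign, each non-zero class in $\Z^2/\gen P$ is $s-a$ for a lattice point $s\in P$ that is not a vertex. This point is unique, except that a point on a side may be replaced by its mirror image in the midpoint of the side.
\item[(F2)] $P$ contains a lattice point at height one over each side. It is unique if the side is primitive.
\end{itemize}

Let $B\subseteq A\subseteq B\cup I$. The points of $I\setminus A$ are \emph{vacant}. A segment or triangle with vertices in $A$ is \emph{empty} if it contains no other point of $A$. A \emph{triangulation of $A$} is a triangulation of $\Delta$ with vertex set $A$. A subdivision is \emph{convex} if it is induced by a concave piecewise linear function.

Convexity is preserved by stellar subdivision $\T\mapsto\T_s$, and by placing a new vertex outside the support \cite[\S4.3]{DRS}. Hence every empty segment or triangle extends to a convex triangulation of $A$. Any two convex triangulations of $A$ are joined by flips in convex quadrilaterals, with convex intermediate subdivisions. Indeed, the functions for which all points of $A$ are vertices form a convex cone, and the walls of the secondary fan correspond to circuits \cite[Ch.~7, \S2]{GKZ}.

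Two empty triangles adjacent along $[a,c]$ are \emph{linked} if $[a,c]$ is not primitive, or if they contain vacant points $p_+,p_-$ at height one over $[a,c]$ with $p_++p_-=a+c$.

\begin{lem}\label{lem:link}
Let $P_\pm$ be empty triangles adjacent along a primitive segment $[a,c]$, both containing vacant points. Their points $p_\pm$ of height one are vacant. If $P_\pm$ are not linked, then $a\in\conv(c,p_+,p_-)$ or $c\in\conv(a,p_+,p_-)$.
\end{lem}
\begin{proof}
By (F2), $p_\pm\in\conv(a,c,x)$ for every lattice point $x\in P_\pm$ off $[a,c]$. Taking $x$ vacant gives the first claim. The second holds because the midpoint of $p_+$ and $p_-$ is a half-integral point of the line $ac$.
\end{proof}

\subsection{Severi varieties}\label{sec:sev}
Let $Z\subset\mathcal M_{g,k}$ be the locus where both coordinates of the divisor $\sum m_ip_i$ are principal. Locally it is cut out by $2g$ equations. The variety $V_{g,B}$ is a $(\C^*)^2$-torsor over an open subset of $Z$. So its components have dimension at least $g+k-1$, and we identify them with components of $Z$. In particular $V_{0,B}$ is irreducible.

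We call $C\in V_{g,B}$ \emph{nodal} if its only singularities are nodes in the torus. There are then $|I|-g$ of them. They impose independent conditions on $H^0(C,\omega_C)$, which is the space of polynomials supported on $I$. Hence they can be smoothed independently, keeping the tangency profile. Near $C$, the closure of $V_{g+j,B}$ therefore consists of smooth branches, one for each set of $j$ nodes. If $C$ lies in the component $V$ and $\nu$ is one of its nodes, then $V+\nu$ denotes the component obtained by smoothing $\nu$.

\subsection{Tropical curves}
A \emph{type} $\Gamma$ is a connected stable graph with $k$ legs, with slopes $u_e\in\Z^2$ on the oriented edges and $m_i$ on the legs, whose outgoing slopes sum to zero at each vertex. Lengths $\ell=(\ell_e)$ on the bounded edges define a homomorphism $\lambda(\ell)\colon H_1(\Gamma)\to\R^2$, sending a cycle to $\sum\ell_eu_e$. The elements of $\ker\lambda$ correspond to maps $h\colon\Gamma\to\R^2$ with the given slopes, up to translation.

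The type is \emph{positive} if $\ker\lambda$ contains a positive vector, and \emph{regular} if $\lambda$ is onto. There are finitely many positive types of given genus, since each coordinate of the slopes is an acyclic flow. A vertex is \emph{flat} if its slopes are parallel. A positive trivalent type without flat vertices is \emph{simple}. The type dual to a convex triangulation is simple, and is embedded by $h$ when $\ell>0$. With our rotation, its slopes are the sides of the triangles.

\begin{lem}\label{lem:types}
\begin{enumerate}
\item Simple types are regular.
\item Contracting one non-loop edge of a positive regular type gives a regular type. A type that contracts along a forest to a positive regular type is positive and regular.
\item Let $\Gamma$ be positive and trivalent, and let $e\ne e'$ be edges containing all its flat vertices. Assume that $\ell_e$ and $\ell_{e'}$ are proportional on $\ker\lambda$. Then $e,e'$ lie in a bounded subgraph $G$ without univalent vertices, whose bivalent vertices lie on $e\cup e'$, and such that $h(G)\subseteq\conv h(e\cup e')$ whenever $\ell\ge0$.
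\end{enumerate}
\end{lem}
\begin{proof}
The transpose of $\lambda$ sends an $\R^2$-valued cycle $(n_f)$ to $(\det(n_f,u_f))_f$. If these determinants vanish around a non-flat trivalent vertex, then $n_f=cu_f$ there, with one constant $c$. As $n_f=0$ on the legs, this proves (1).

For (3), let $G$ be the support of a cycle whose image is the relation between $\ell_e$ and $\ell_{e'}$. A vertex of $G$ off $e\cup e'$ is trivalent in $G$. For $\ell>0$ it is interior to the convex hull of its neighbors. This gives the inclusion, which passes to the limit.

The first claim of (2) holds since $\ell_e\not\equiv0$ on $\ker\lambda$. For the second, give the new edges small lengths and correct the old ones.
\end{proof}

\section{The invariants}

\subsection{The lattice and the correlator}
Modulo $d_LL$, the map $\rho$ factors through the homology of the closed surface, and $\theta$ is the cup product of its two coordinates. So $L$ and $\theta$ are well defined and locally constant. We call a component \emph{primitive} if $L=\Z^2$.

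The map $\rho$ is zero on the vanishing cycle of a node $\nu$. Hence $L(V+\nu)$ is generated by $L(V)$ and the class of a loop through $\nu$. If the two lattices agree, so do the correlators.

\subsection{The branch partition}\label{sec:branch}
Assume that $\Z^2$ is exceptional, with $I=\{1,\dots,n\}\times\{0\}$ and $n\ge2$. The endpoints of $\Delta\cap\{y=0\}$ are $(0,0)$ and $(n+1,0)$. Those not in $B$ are the \emph{free ends}, and $\epsilon$ is their number. A curve $C\in V_{g,B}$ has an equation
\[
a(x)^2y+p(x)+c(x)^2y^{-1}=0 .
\]
View $P_\pm:=p\pm2ac$ as binary forms of degree $n+1$. Their product is the discriminant.

Suppose that $C$ is nodal. Then $P_+$ and $P_-$ have no common root, since $C$ is smooth along $\partial X$. The nodes correspond to double roots. The other roots are simple, and are the $2g+2$ branch points of $x$. The value $0$ or $\infty$ is a root exactly when the corresponding end is free.

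Let $o_\pm$ be the number of simple roots of $P_\pm$ in $\C^*$, so that $o_++o_-=2g+2-\epsilon$. The \emph{branch partition} is the pair $(o_+,o_-)$. It is unordered if $\epsilon=0$. Otherwise we fix a free end, and choose the sign so that it is a root of $P_+$.

This pair is locally constant on nodal curves. Smoothing a node that is a root of $P_\pm$ adds $2$ to $o_\pm$. Finally,
\begin{equation}\label{eq:opos}
o_+,o_->0\quad\text{on a primitive component.}
\end{equation}
Indeed, $(ay\mp c)^2=-yP_\pm$ on $C$. If $o_\pm=0$, then some $x^jy$ is a square on $F$, so $\rho$ is not onto.

\section{The case of genus one}
Let $\xi,\eta$ be a symplectic basis of $\C/(\Z+\tau\Z)$, and $z_i\in\C$ the positions of the punctures in the corresponding fundamental domain. By Abel's theorem, $\rho$ is induced by an algebraic map to the torus if and only if
\begin{equation}\label{eq:abel}
\sum z_im_i=\rho(\eta)-\tau\rho(\xi).
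\end{equation}

\begin{prop}\label{prop:one}
A component of $V_{1,B}$ is determined by $(L,\theta)$, and $\theta$ is invertible in $\Z/d_L$. If $\theta=0$, then its closure contains $V_{0,B}$.
\end{prop}
\begin{proof}
Write $L/\gen B\cong\Z/d\times\Z/d'$ with $d=d_L$ dividing $d'$. The pair $(\rho(\xi),\rho(\eta))$ generates this group, so its determinant $\theta$ is invertible modulo $d$. Changing the lifts $z_i$ changes the pair in \eqref{eq:abel} by arbitrary elements of $\gen B$. Changing the basis acts through $SL_2(\Z)$, which surjects onto $SL_2(\Z/d')$. So we can make the second coordinates of the pair equal to $(0,1)$, and then the first ones equal to $(\theta,0)$. Thus all curves with given $(L,\theta)$ solve one linear system. Its solutions with distinct punctures form a connected manifold of dimension $k-2$, modulo translation. This proves the first statement.

If $\theta=0$, then $d=1$ and we may take $\rho(\xi)=0$. Letting $\tau\to i\infty$ gives a $(k-3)$-dimensional family of rational curves, each with two points having the same image. Suppose that it does not dominate $\mathcal M_{0,k}$. Then the two points move, so the map on the nodal curve factors through a multiple cover of $\mathbb P^1$. Smoothing these covers shows that the general solution of \eqref{eq:abel} is a multiple cover, a contradiction.
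\end{proof}

\section{Deformation of stable curves}
Fix an oriented surface $F$ of genus $g$ with $k$ punctures, and $\rho\colon H_1(F,\Z)\to\Z^2$ with values $m_i$ around the punctures. Let $Z(\rho)$ be the locus in Teichm\"uller space where $\rho$ is induced by an algebraic map. It is open and closed in the preimage of $Z$. A multicurve $\sigma\subset F$ has a type: its dual graph, with slopes given by $\rho$.

Let $\Tb(F)$ be the bordification of Teichm\"uller space that covers the real oriented blow-up of $\overline{\mathcal M}_{g,k}$ along its boundary. Near a point where exactly $\sigma$ is pinched, it has coordinates $t_e=\log q_e\in[-\infty,0)+i\R$ for $e\in\sigma$, where the $q_e$ are plumbing parameters, and further complex coordinates $\zeta$. We call the numbers $\im t_e$ the \emph{phases}.

A boundary point is \emph{tame} if it has arbitrarily small neighborhoods meeting $Z(\rho)$ in a non-empty connected manifold. A tame point determines a component of $Z$, and this component is constant along any path of tame points.

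Choose a symplectic basis $\xi_i,\eta_i$ such that the $\xi_i$ are disjoint from $\sigma$ and their span contains the classes of its curves. Let $\omega$ be the $\C^2$-valued differential with simple poles at the punctures and periods $2\pi i\rho$ on the $\xi_i$ and around the punctures. Then $Z(\rho)$ is given by $\int_{\eta_i}\omega=2\pi i\rho(\eta_i)$. The form $\omega$ extends holomorphically to the nodal fibers, and crossing the neck $e$ contributes $\pm u_et_e$ to a period, up to a holomorphic term \cite[Ch.~III]{Fay}. So the $2g$ equations take the form
\begin{equation}\label{eq:glue}
\lambda(t)+\Phi(q,\zeta)=0,
\end{equation}
with $\Phi$ holomorphic and $\lambda$ the linear map of the type. The next lemma applies to any system of this form with $\lambda$ real.

\begin{lem}\label{lem:tame}
A boundary point with phases $\vartheta$ and coordinates $\zeta_0$ is tame if
\begin{itemize}
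\item[(P)] $\ker\lambda$ contains a positive vector;
\item[(R)] $(\lambda,\partial_\zeta\Phi(0,\zeta_0))$ is onto $\C^{2g}$;
\item[(S)] $\Phi(0,\zeta_0)+i\lambda(\vartheta)\in\lambda(\R^\sigma)$.
\end{itemize}
Then $Z(\rho)$ has dimension $g+k-3$ nearby. Condition {\rm(S)} holds at every limit of solutions.
\end{lem}
\begin{proof}
Write $\Phi=\lambda(\Phi_1)+\Phi_2$, with $\Phi_2$ in a real complement of the image of $\lambda$, complexified. Replace $t$ by $t+\Phi_1$. By (R), we may take $\Phi_2$ as part of the coordinates $\zeta$. The equations become $\lambda(t)=0$ and $\Phi_2=0$, which are linear. Their solutions in a convex neighborhood form a convex set, non-empty by (P) and (S). The last claim is immediate.
\end{proof}

\begin{lem}\label{lem:zero}
A pants decomposition $\sigma$ of positive regular type determines a component $V(\sigma,\rho)$ of $Z$. If a multicurve $\sigma_0$ has positive regular type and pieces of genus zero, then all pants decompositions containing it determine the same component.
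\end{lem}
\begin{proof}
The boundary points where at least $\sigma_0$ is pinched form an $\R^{\sigma_0}$-bundle over a connected space. Conditions (P) and (R) hold at all of them, by Lemma~\ref{lem:types}(2). Condition (S) is affine in the phases of $\sigma_0$, with surjective linear part. So it cuts out an affine subbundle, which is connected.
\end{proof}

In particular, suppose that contracting one non-loop edge of the type of $\sigma$ leaves it positive. Then we may resolve the four-valent vertex in any way without changing the component. We call this \emph{crossing a wall}.

\begin{lem}\label{lem:lift}
Let $\sigma_0$ have regular type and cut $F$ into pairs of pants and a torus $F_0$. Assume that $F_0$ has either three punctures with non-parallel slopes, or four punctures with slopes $u_i$ such that $u_1+u_2\neq0$ is horizontal and $u_1,u_3$ are not. Let $\gamma$ be a path in $\Tb(F_0)$ in the closure of the solutions of \eqref{eq:abel} for $F_0$. Assume that along $\gamma$:
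\begin{enumerate}
\item rational tails occur only in the second case, and carry $\{z_1,z_2\}$ or $\{z_3,z_4\}$;
\item the type of $\sigma_0$ together with the pinched curves admits positive lengths in $\ker\lambda$, which are equal on the two tails when both are present.
\end{enumerate}
Then $\gamma$ lifts to a path of tame points, and the tame points over each point of $\gamma$ form a connected set.
\end{lem}
\begin{proof}
Take $\xi_1,\eta_1\subset F_0$, and call the two equations of $\eta_1$ inner. They do not contain the terms $t_e$ with $e\in\sigma_0$, and where $\sigma_0$ is pinched they reduce to \eqref{eq:abel}. By regularity, the linear part of the other equations in these $t_e$ is onto. So the other equations impose only a solvable affine condition on the phases of $\sigma_0$. It remains to check (R) for the inner equations.

The stable curve of $F_0$ consists of the tails and a core, which is smooth or a cycle of rational curves. As coordinates $(t,\zeta)$ we can use linear combinations of $2\pi i\tau$ and the $2\pi iz_j$, together with $\log(z_1-z_2)$ or $\log(z_3-z_4)$ for a tail. If there is at most one tail, two punctures with independent slopes move freely, and (R) follows from \eqref{eq:abel}.

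Suppose that there are two tails, with parameters $q_1,q_2$, and take $\xi_1,\eta_1$ in the core. The horizontal equation has a non-zero linear part, a multiple of $z_1-z_3$. Passing to the limit in \eqref{eq:abel} shows that $\rho(\xi_1)$ and $\rho(\eta_1)$ are horizontal. Hence the vertical coordinate of $\omega$ vanishes on the core whenever $q_1=q_2=0$, for all values of the other parameters. The vertical equation therefore reads $U_1q_1+U_2q_2=0$ with $U_j$ holomorphic. Where $\sigma_0$ is pinched, it is $H(z_1-z_2)+H'(z_3-z_4)=0$ with $HH'\ne0$. So the $U_j$ are units, and locally the equation is equivalent to $t_1-t_2+\log(-U_1/U_2)=0$. The new system satisfies (R), and it satisfies (P) by (2).
\end{proof}

\section{States and moves}

\subsection{States}
A \emph{state} is a subset $S\subseteq I$ of size $g$ with vectors $b_s\in\Z^2$ for $s\in S$. We always write $A=B\cup S$.

Remove from $\Delta$ small discs around the points of $A$, and glue two copies along the boundaries of the discs. The interior $F_A$ of the result has genus $g$ and $k$ punctures. Let $\beta_s$ be the circle around $s\in S$. A path from $a\in A$ to $c\in A$ doubles to a loop $\alpha_{ac}$. Define $\rho$ by
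\[
\rho(\alpha_{ac})=c-a,\qquad\rho(\beta_s)=b_s,
\]
and orient $F_A$ so that $\rho$ has the values $m_i$ around the punctures.

The edges of a convex triangulation of $A$ double to a pants decomposition of the dual type. Flips are wall crossings, so the resulting component $V(S,b)$ of $Z$ does not depend on the triangulation. Its invariants are
\begin{equation}\label{eq:inv}
L=\gen A+\sum\Z b_s,\qquad\theta=\pm\sum\det\nolimits_L(s,b_s),
\end{equation}
with a universal sign. Conversely, any $(F,\sigma,\rho)$ whose type is dual to a convex triangulation of $A$ is homeomorphic to this model for some $b$.

\begin{prop}\label{prop:states}
Every irreducible component $V$ of $V_{g,B}$ is of the form $V(S,b)$.
\end{prop}
\begin{proof}
\emph{Step 1: a simple type.} The curves of $V$ pass through $g+k-1$ general points. Let these points degenerate with generic rational valuations. We get a one-parameter family in $V$, whose stable limit has a positive type $\Gamma$ and whose tropical curve passes through $g+k-1$ generic points.

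The \emph{moments} $\det(u_e,h(e))$ form a flow on $\Gamma$, legs included, and flows form a space of dimension $b_1(\Gamma)+k-1$. Each point prescribes one moment, and there are finitely many types. So $b_1(\Gamma)=g$, and every flow is the flow of moments of some $h$.

A subgraph without legs attached at a single vertex would have zero slopes, by the maximum principle. By stability it would carry a non-zero flow, which is impossible. Hence flows take all values of sum zero at each vertex. There the moments depend only on the position of the vertex, so the vertex is trivalent and not flat. Thus $V=V(\sigma,\rho)$ for a pants decomposition of simple type.

\emph{Step 2: a flat surface.} For each vertex of a simple type, take the triangle whose counterclockwise sides are its slopes. Glue these triangles by translations into a flat surface $\Sigma$, which has $k$ vertices on its boundary. The rotated gradient of a piecewise linear function $\psi$ on $\Sigma$ is a map $h$. Its lengths satisfy $\ell_e(\psi)>0$ if and only if $\psi$ is strictly concave across $e$.

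Call a vertex $o$ of $\Sigma$ \emph{bad} if it is interior with angle greater than $2\pi$, or on the boundary with angle greater than $\pi$. Let $\psi_o$ be the piecewise linear function equal to $1$ at $o$ and to $0$ at the other vertices. Consider the simple types representing $V$ for which $\Sigma$ has maximal area. Suppose that one of them has a bad vertex, and choose it and $o$ so that $\int_\Sigma\psi_o$ is minimal.

Some $\ell_e(\psi_o)$ is positive. Otherwise $\psi_o$ is convex on straight segments. As the angle at $o$ exceeds $\pi$, it then equals $1$ on a generic short segment through $o$, hence on a triangle, and hence everywhere. This contradicts $k\ge3$.

So for generic positive $\ell\in\ker\lambda$, the ray $\ell-t\ell(\psi_o)$ leaves the positive cone through the interior of a facet. Let $E$ be the set of edges vanishing there. Their length functions are proportional, and $\ell_e(\psi_o)>0$ for $e\in E$.

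\emph{Step 3: $E$ is a single edge.} We first check that $b_1(E)\le1$. A non-zero cycle in $E$, viewed as a flow, defines a variation of $h$. If this variation fixed the lengths on $E$, it would translate a component of the support of the cycle by some $x\ne0$. All edges leaving this component would be parallel to $x$, since their moments do not vary. By the maximum principle for $\det(h,x)$, the vertices of the component would be flat. Hence $H_1(E,\R)$ injects into the line of possible lengths on $E$.

Suppose that $|E|\ge2$, and apply Lemma~\ref{lem:types}(3) to $e,e'\in E$, chosen adjacent if possible.
\begin{itemize}
\item If they are adjacent, then $h(G)$ is a point on the facet, so $G\subseteq E$. Thus $G$ is a circle with at most three vertices. A simple type has no shorter circles, so $G$ is a triangle.
\item Otherwise the edges of $E$ are disjoint, and $h(G)$ lies in a segment on the facet. Then $G$ has no trivalent vertex. So it is a quadrilateral whose two other sides are parallel and traversed in opposite directions, that is, a trapezoid.
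\end{itemize}
In both cases $h(G)$ bounds a convex polygon for $\ell>0$. The triangles of the vertices of $G$ therefore surround an interior vertex $s$ of $\Sigma$ of angle $2\pi$, and $s\neq o$. The inequality $\ell_e(\psi_o)>0$ says that $\psi_o(s)=0$ exceeds a convex combination of the values at the neighbors of $s$. This is absurd. So $E=\{e\}$, and we may cross the wall.

\emph{Step 4: crossing the wall.} Let $Q$ be the union of the two triangles at $e$. If $Q$ is strictly convex, the flip preserves $\Sigma$ and decreases $\int\psi_o$. If $Q$ has a reflex angle, the resolution along the other diagonal is simple and has larger area. Both contradict our choices.

So $Q$ has an angle $\pi$, necessarily at $o$. The resolution along the other diagonal has the same area and one flat vertex $y$. Two edges $e_1,e_2$ leave $y$ in the same direction, with slopes $u_1,u_2$. They are not both legs, since $o$ is bad. Slide $y$ in this direction until an edge contracts.

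For generic lengths only one edge contracts, say $e_1$. Otherwise Lemma~\ref{lem:types}(3) would put $h(G)$ in a line, although $G$ contains two non-parallel edges at the far end of $e_1$. The new four-valent vertex has slopes $-u_1-u_2,\ u_2,\ u',\ u''$ with $u'+u''=u_1$. Resolve it by pairing $u_2$ with $u''$. The resulting type is simple, and has larger area since $|\det(u_1+u_2,u')|>|\det(u_1,u')|$. This contradiction shows that there are no bad vertices.

\emph{Step 5.} The $m_i$ span the plane, so by Gauss--Bonnet $\Sigma$ is a flat disc with convex boundary. Hence it is $\Delta$ with a convex triangulation, except that the segments on each side may be permuted. To exchange two consecutive segments $[a,v]$ and $[v,c]$ of a side, pass by flips to a triangulation $\T_v$, where $\T$ is convex and omits $v$. Then cross the wall of the edge at $v$.
\end{proof}

\subsection{The moves}
The Dehn twist along $\alpha_{ac}$, for an empty segment $[a,c]$, shows that $V(S,b)=V(S,b\pm\tw_{ac})$. Here $\tw_{ac}$ has the value $c-a$ at $a$, the value $a-c$ at $c$, and is zero elsewhere. Values on $B$ are ignored. This move is a \emph{twist}.

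The other two moves displace one point $s\in S$. In this context the words ``empty'' and ``vacant'' refer to $A\setminus s$. For an empty triangle $P\ni s$, set
\[
\Lambda(s,P):=\gen{P,s}+\Z b_s .
\]
Twists can change $b_s$ by any element of $\gen{P,s}$.

\begin{lem}[Slide]\label{lem:slide}
Set $\Lambda=\Lambda(s,P)$. Let $s'\in P\cap(s+\Lambda)$ be vacant, with $\Lambda/\gen{P,s'}$ cyclic. Then $V(S,b)$ has a state in which $s$ is replaced by $s'$ and $\Lambda(s',P)=\Lambda$.
\end{lem}
The quotient is cyclic if $s'-s\in\Z b_s$, or if $s'-a$ is primitive in $\Lambda$ for a vertex $a$ of $P$.
\begin{proof}
Extend $P$ to a convex triangulation $\T$ of $A\setminus s$. If $s$ lies on a side of $P$, push this side slightly outwards. The edges of $\T$ then cut out of $F_A$ a torus $F_P$ with three punctures, and $\rho(H_1(F_P))=\Lambda$. So the homology of the closed torus surjects onto $\Lambda/\gen P$. By the hypothesis and the Chinese remainder theorem, some primitive class $\xi'$ maps to $s'-a$, where $a$ is a vertex of $P$. We construct a path to which Lemma~\ref{lem:lift} applies.

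For three punctures, the solutions of \eqref{eq:abel} are $z_j=x_j+\tau y_j$ with real constants $x_j,y_j$, up to translation. Move $\tau$ to the cusp where $\xi'$ is pinched, ending along a vertical ray in a basis $(\xi',\eta')$. In this basis the $y_j$ cut $\R/\Z$ into three arcs, possibly of length zero. The values of $\rho$ on the corresponding horizontal loops differ by the sides of $P$. So they are $\pm(s''-a_j)$, where the $a_j$ are the vertices and $s''$ is a lattice point. Equation \eqref{eq:abel} says that the lengths of the arcs are the barycentric coordinates of $s''$. By (F1), $s''$ is $s'$ or its mirror image.

If $s'$ is interior to $P$, we have reached a pants decomposition dual to $\T_{s'}$. Likewise, if $s$ is interior, the given decomposition dual to $\T_s$ is the end of such a ray.

Suppose that $s$ or $s'$ lies on a side $[a,c]$, which we take horizontal, and let $P'$ be the adjacent triangle. We use the four-punctured torus over $P\cup P'$. The remaining multicurve has regular type by Lemma~\ref{lem:types}(2). Let $z_1,z_2$ correspond to the other sides of $P$, and $z_3,z_4$ to those of $P'$. The path above runs in the locus $z_3=z_4$, and along it $z_1=z_2$ holds identically or nowhere. At the cusp the core has two components, carrying $z_1,z_2$ and $z_3,z_4$. The vertical part of \eqref{eq:abel} reads
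\[
H(z_1-z_2)+H'(z_3-z_4)=\text{a real constant},\qquad HH'\ne0 .
\]
Staying at $\im\tau=\infty$, let $z_3-z_4$ run along the imaginary axis from $0$ to $\pm i\infty$. At the two ends both components break, and the types are dual to the stellar subdivisions of $\T$ at the given point and at its mirror image.

For $s'$ we choose the appropriate end. For $s$ we run this path backwards. The curves pinched at the various points $z_3-z_4\in\Z$ differ by Dehn twists along the curve pinched at infinity, and we choose the one bounding $F_P$.

The intermediate types arise from that of $\T$ by doubling all or part of one edge, or by putting a bivalent vertex on it. So they satisfy condition (2) of Lemma~\ref{lem:lift}. Finally, identify the end result with the model of a state in such a way that $F_P$ is preserved. Then $\Lambda(s',P)=\Lambda$.
\end{proof}

\begin{lem}[Jump]\label{lem:jump}
Let $P=acz$ and $P'=acz'$ be adjacent empty triangles, and $s\in P\setminus[a,c]$. If $s':=a+c-s$ is a vacant point of $P'$, then $V(S,b)$ has a state in which $s$ is replaced by $s'$.
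\end{lem}
\begin{proof}
Since $s'\in P'$, the quadrilateral $ascz'$ is strictly convex. Note also that if $s\in[a,z]$, then the angle of $P\cup P'$ at $a$ is less than $\pi$, and similarly for the other sides. So a side containing $s$ or $s'$ lies on the boundary of $R:=\conv(P\cup P')$.

Triangulate $R$ by $P$, $P'$, and a third triangle if necessary. Insert the other points of $A\setminus s$ in $R$ by stellar subdivisions, and place the remaining ones, each outside the hull of the previous ones. Call the result $\T$. The same procedure, started by placing $z$ on $ascz'$, shows that erasing $[a,c]$ from $\T_s$ leaves a convex subdivision.

Cross this wall, pairing opposite sides of $ascz'$. The two new vertices have the slopes of the triangles $as'z'$ and $s'cz'$. If $s'$ lies on a side of $P'$, one of them is flat. In that case slide it to the next vertex, dual to the triangle beyond this side, and cross the wall so that this triangle is subdivided at $s'$.

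The type we reach is obtained from $(\T_s)_{s'}$ by removing the parallelogram $ascs'$ and gluing its opposite sides. This description is symmetric in $s$ and $s'$. So the symmetric wall crossings, in reverse order, lead to the type dual to $\T_{s'}$.
\end{proof}

Twists, slides, jumps, and their inverses are the \emph{moves}. A slide or a jump changes the pants decomposition inside a subsurface of genus one, whose homology is generated by $\beta_s$ and loops $\alpha_{ac}$. The change depends only on the restriction of $\rho$ to this subsurface. We identify the two models by the identity outside it, so each other $\beta_x$ changes by a cycle in the subsurface. Hence:
\begin{itemize}
\item[$(\star)$] If a sequence of moves takes $(S,b)$ to $(S',b')$, and $c$ is supported on points that are not displaced, then it takes $(S,b+c)$ to $(S',b'+c)$.
\end{itemize}
We call $c$ \emph{inessential} for $S$ if $V(S,b+c)=V(S,b)$ for all $b$. By $(\star)$, the vector $\tw_{ac}$ is inessential whenever the points of $S$ strictly between $a$ and $c$ can be moved off $[a,c]$, for every $b$, without displacing $a$ or $c$.

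\subsection{Nodes}
\begin{prop}\label{prop:nodes}
\begin{enumerate}
\item Each $V(S,b)$ is a component of $V_{g,B}$, and its general curve is nodal.
\item If $b_s=0$, then $V(S,b)=V'+\nu$, where $V'$ has the lattice and the correlator of $(S\setminus s,b)$.
\item For every node $\nu$, the component $V(S,b)+\nu$ has a state on $S\cup h$ for some vacant $h$. Its lattice is generated by $h$ and the lattice of $(S,b)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fix a convex triangulation of $A$. Approach a tame point with $\mathrm{Re}\,t=-R\ell+O(1)$, where $\ell>0$ and $R\to\infty$. The tropical limit is embedded, so different pants and necks are asymptotically separated in the torus.

On the pair of pants of a triangle $P$ with sides $u_j$, the map converges after translation to $z\mapsto z^{u_1}(1-z)^{u_2}$. The image determines $|z|$ and $|1-z|$, so each fiber has at most two points. Moving such a pair to $0,\infty$, we see that pairs correspond to solutions of $\prod w_j^{u_j}=1$ with distinct $w_j\in\C^*$, up to scaling and inversion. The solutions up to scaling form a group isomorphic to $\Z^2/\gen P$. By (F1), there are $|P^\circ\cap\Z^2|$ pairs. In particular, our curves map birationally.

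Consider the neck $uv=q$ of an edge of lattice length $w$. Choose monomial coordinates $x,y$ of orders $0,w$ along it. On the two adjacent pants $d\log x$ has two poles and no zeros. So $\log x=c_0+c_1u+c_2v+\cdots$, where $c_1,c_2$ have non-zero limits. Put $u=z\sqrt{qc_2/c_1}$. After rescaling, $(\log x-c_0,y)$ converges to $(z+z^{-1},z^w)$. This curve has $w-1$ distinct double points, at $z^{2w}=1$, $z\ne\pm1$.

All these double points persist, and their number is $|I|-g$. The arithmetic genus is $|I|$, so they are nodes and there is no other singularity.

(2) Follow the path of Lemma~\ref{lem:slide}, but end at the cusp of the class of $\beta_s$. The $y_j$ coincide, so a single further curve $\xi$ is pinched, and $\rho(\xi)=0$. Since $\rho$ is injective on the span of the punctures of $F_P$, the curve $\xi$ is homologous to $\pm\beta_s$. The map $\lambda$ does not involve $t_\xi$, so the solutions extend to $q_\xi=0$.

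There we get a family of dimension one less, of curves of genus $g-1$ with two points identified, near a tame point dual to $\T$. As in (1) these curves map birationally, so they fill a component $V'$. Its invariants are read off from $\rho$ on $\beta_s^\perp/\beta_s$. Now apply \S\ref{sec:sev}.

(3) Carry $\nu$ to the curves considered in (1), and smooth it slightly. Choose markings with bounded phases. Then the periods are bounded, so $\rho$ is constant along a subsequence. The stable limit has a non-separating node, either on a pair of pants or on a rational bridge in a neck. Its vanishing cycle $\xi$ has $\rho(\xi)=0$.

So the limit is the end of a vertical ray as in the proof of Lemma~\ref{lem:slide}, with two tails in the case of a bridge. Follow that proof to the cusp of a class dual to $\xi$. This gives a state on $S\cup h$, where $h$ is interior to the triangle or to the edge. The last claim holds because this class is that of a loop through $\nu$.
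\end{proof}

The locus $Z(\rho)$ does not change if we regard $\rho$ as a map to its image $L$. So by Propositions~\ref{prop:states} and~\ref{prop:nodes}(1), the components with lattice $L$ are the primitive components for the same polygon in the lattice $L$. From now on we use this to reduce to primitive components.

\section{Lowering the genus}

\begin{lem}\label{lem:cross}
Let $P\ni s$ and $P'$ be empty triangles adjacent along $[a,c]$, and $\Lambda=\Lambda(s,P)$. If $c-a$ is not primitive in $\Lambda$, then $s$ can be moved to the interior of $[a,c]$ so that $\Lambda(s,P')\supseteq\Lambda$.
\end{lem}
\begin{proof}
Slide $s$ to the point of $[a,c]$ with $s-a$ primitive in $\Lambda$. The group $\Lambda/\Z(s-a)\cong\Z$ is generated by $b_s$ and $\gen P$. After adding an element of $\gen P$ to $b_s$, it is also generated by $b_s$ and $\Lambda\cap\gen{P'}$.
\end{proof}

Call $s$ \emph{free} in $P$ if $\Lambda(s,P)=\Z^2$. A free point can be moved to any linked triangle and remain free. For a non-primitive side this is Lemma~\ref{lem:cross}. For a primitive side, slide to height one and jump.

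\begin{lem}\label{lem:float}
Fix a triangulation of $A\setminus s$ and a triangle $P\ni s$. Displacing only $s$, one can reach a triangle $P'\ni s$ with $\Lambda':=\Lambda(s,P')$ containing the initial lattice $\Lambda(s,P)$, such that either
\begin{enumerate}
\item[(i)] $b_s=0$, or
\item[(ii)] $\Lambda'\supseteq\gen{A\setminus s}$, and $s$ can be moved to the interior of any interior edge.
\end{enumerate}
\end{lem}
\begin{proof}
Take a maximal attainable $\Lambda'$ containing the initial lattice. Suppose that $\Lambda'/\gen{P'}$ is cyclic for some attainable position with this lattice. By (F1), a generator is represented by a point $s'\in P'$. If $s'$ lies on a side, then so does $s$, so $s'$ is vacant in any case. Slide to $s'$, and twist $b_{s'}$ to zero.

Otherwise, in every such position $\gen{P'}\subseteq p\Lambda'$ for some prime $p$. By Lemma~\ref{lem:cross} and maximality, $s$ then crosses every interior side, keeping the lattice $\Lambda'$. This gives (ii).
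\end{proof}

\begin{lem}\label{lem:degen}
If $g\ge2$, every component has a state with some $b_s=0$.
\end{lem}
\begin{proof}
Choose a state of the component and $t\in S$ with $|t|$ minimal. Apply Lemma~\ref{lem:float} to some $s\ne t$ and a triangulation containing $[0,t]$. Case (ii) contradicts minimality.
\end{proof}

The \emph{star} of $t\in I$ is the triangulation of $B\cup t$ by the segments $[t,v]$, $v\in B$.

\begin{lem}\label{lem:star}
If $I$ is not collinear, then any two triangles of the star of $t$ that contain vacant points are joined by a chain of linked triangles.
\end{lem}
\begin{proof}
Using a third point if necessary, it suffices to follow a segment between vacant points that avoids $t$. Suppose that it crosses a triangle $tvv'$ from side to side. Its points have height at least one over the line $vv'$, so $t$ has height at least two. By (F2), the triangle contains a vacant point.

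Now apply Lemma~\ref{lem:link} to a primitive edge $[t,v]$ crossed by the segment. We have $v\notin\conv(t,p_+,p_-)\subset\Delta^\circ$. Seen from $t$, the points $p_\pm$ lie in the angle subtended by the segment, which is less than $\pi$. So $t\notin\conv(v,p_+,p_-)$.
\end{proof}

\begin{prop}\label{prop:two}
Let $V$ be a primitive component of genus two.
\begin{enumerate}
\item $V$ has a state $S=\{s,t\}$ with $s-t$ primitive and $s$ free in the star of $t$.
\item If $I$ is not collinear, then $V$ has a state on any pair in $I$ that forms a unimodular triangle with a point of $B$.
\end{enumerate}
In all cases, $V$ has a state forming a unimodular triangle with a point of $B$.
\end{prop}
\begin{proof}
(1) Among the states with $b_s=0$ and the triangles $P\ni s$ of the star of $t$, choose one with $\Lambda=\Lambda(s,P)$ of least index. Slide $s$ towards $t$ until $u=s-t$ is primitive in $\Lambda$. We still have $\Lambda=\gen{P,s}$, so we can restore $b_s=0$. Write $u=nu_0$ with $u_0$ primitive in $\Z^2$.

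A point of $B$ hidden from $t$ by $s$ is a vertex of $P$, so it differs from $t$ by a multiple of $u$. Hence twists change $b_t$ by arbitrary elements of $\gen A$. Also $\gen A+\Z b_t=\Z^2$. So for a triangle $P'\ni t$ of the star of $s$, we can achieve $\det(u_0,\Lambda(t,P'))=\Z$. Then
\begin{equation}\label{eq:index}
[\Z^2:\Lambda(t,P')]\le n .
\end{equation}

Apply Lemma~\ref{lem:float} to $t$. In case (ii), $t$ becomes free. In case (i), minimality shows that $\Lambda$ has index at most $n$. As $u_0$ has order $n$ modulo $\Lambda$, we get $\Z^2=\Lambda+\Z u_0$. Return to the state before $t$ was displaced, and twist $b_t$ to $ju_0$ with $j$ prime to $n$. Slide $t$ to $s-u_0$, and make $b_t=0$. Now repeat the argument for \eqref{eq:index} with the roles exchanged and $n=1$. It makes $s$ free.

In either case, slide the free point towards the other one.

(2) Fix $v\in B$. We first arrange that $s$ is free and $t-v$ is primitive. Suppose that $t-v=nu$ with $u$ primitive and $n\ge2$. By Lemma~\ref{lem:star}, move $s$ to $v+u$. There $\tw_{st}+(n-1)\tw_{sv}$ changes $b_t$ by $-(n-1)u$ and fixes $b_s$.

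Next move $s$ to a point of $I$ at height one over the line $vt$, which exists by (F2). By $(\star)$, we can still change $b_t$ by $(n-1)u$. Twists change it by $nu$ and by $s-t$. So we may take $b_t=u$. Then $t$ is free and $s-v$ is primitive, and we exchange the names.

Now $s$ can be moved to any $s'\in I$ with $vts'$ unimodular. After that, twists make $t$ free, and we can repeat with the roles exchanged. Any two points $t,t'\in I$ that are primitive from $v$ are joined by a chain of such steps. Indeed, take the convex hull of the lattice points of $vtt'$ other than $v$, and follow the part of its boundary facing $v$. This proves (2).

The last claim follows from (2), or from (1) if $I$ is collinear.
\end{proof}

\begin{prop}\label{prop:same}
If $g\ge3$, every component $V$ is of the form $V'+\nu$ with $L(V')=L(V)$.
\end{prop}
\begin{proof}
We may assume that $V$ is primitive. By Lemma~\ref{lem:degen} and Proposition~\ref{prop:nodes}(2), $V=V_1+\nu$ for some $V_1$. If $g\ge4$, then by induction $V_1=V_2+\nu'$ with $L(V_2)=L(V_1)$. Smoothing the two nodes in the other order gives $V=(V_2+\nu)+\nu'$, and $V_2+\nu$ is primitive.

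Let $g=3$. Apply Proposition~\ref{prop:two} to $V_1$ in its own lattice, and then Proposition~\ref{prop:nodes}(3). We get a state of $V$ and a point $v\in B$ with $\gen{S\cup v}=\Z^2$. At most one triple of these four points is collinear, and its middle point lies in $S$. So some $x\in S$ is joined to the other three points $v,x',x''$ by empty segments. Twist $b_x$ to zero.

The group $\Z^2/\gen{A\setminus x}$ is cyclic, of order $r$ say, generated by the common class of $v-x$, $x'-x$, and $x''-x$. Let
\[
n(v-x)+n'(x'-x)+n''(x''-x)=0
\]
be a primitive relation. If a prime $p$ divides $n'$ and $n''$, then $v-x\in p\Z^2$, so $p\nmid r$. Adding $j(n\,\tw_{xv}+n'\tw_{xx'}+n''\tw_{xx''})$ keeps $b_x=0$. For each prime $p\mid r$, at most one residue of $j$ makes both $b_{x'}$ and $b_{x''}$ divisible by $p$ in this group. So for suitable $j$ they generate it, and Proposition~\ref{prop:nodes}(2) gives a primitive $V'$.
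\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec:pf1}
The conditions on $L$ are necessary by Proposition~\ref{prop:states} and \eqref{eq:inv}. Assume that they hold, and reduce to $L=\Z^2$. Write $d=d_L$.

For $g=1$, choose a primitive $s\in I$. Given an invertible residue modulo $d$, choose $b_s$ with $\det(s,b_s)$ in this class and prime to the index of $\gen B$. This state is primitive, and Proposition~\ref{prop:one} completes the proof of (1).

Let $g\ge2$. Choose a linear function $f$ that is injective on $\Delta\cap\Z^2$ and close to an inner normal of a side of $\conv I$. Order $I=\{s_1,s_2,\dots\}$ by increasing $f$. Take as origin a vertex $v$ of $\Delta$ strictly beyond this side. Set $S_m=\{s_1,\dots,s_m\}$.

The set $S_m\cup v$ contains all lattice points of its convex hull. In particular $vs_1s_2$ is unimodular. So all states on $S_g$ are primitive, and they realize every correlator. Define the \emph{torque} $\Theta(b):=\sum\det(s,b_s)\in\Z$. Twists between points of $S\cup v$ have torque zero. Conversely,
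\begin{equation}\label{eq:torque}
\text{a vector on $S_m$ of torque zero is a sum of twists along primitive segments in $S_m\cup v$.}
\end{equation}
Indeed, for $j\ge2$ the point $s_j$ is a vertex of a unimodular triangle in $S_j\cup v$. So we can clear the values at $s_m,\dots,s_2$ in turn, and what remains is a multiple of $\tw_{s_1v}$.

Collinear $I$ is treated in \S\ref{sec:pf2}. Assume here that $I$ is not collinear. We prove by induction that \emph{every primitive component has a state on $S_g$, and $V(S_g,b)$ depends only on $\Theta(b)$ modulo $d$}.

For $g=2$, the first claim is Proposition~\ref{prop:two}(2). Each $\tw_{s_iw}$ with $w\in B$ is inessential: if the other point lies on $[s_i,w]$, it can be made free and moved off the line by Lemma~\ref{lem:star}. The torques $\det(s_i,w)$ generate $d\Z$, and \eqref{eq:torque} gives the second claim.

Let $m=g-1\ge2$ and $K=S_m\cup v$. We need two lemmas about the vacant points of $B\cup S_m$.

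\begin{lem}\label{lem:chain}
These vacant points are covered by a chain of linked empty triangles.
\end{lem}
\begin{proof}
Set $r=s_m$. Let $Q$ be the convex hull of the points of $B\cup S_m$ with $f\le f(r)$, and let $w_1,\dots,w_j$ be the remaining points of $B$, in order. The closure of $\Delta\setminus Q$ is a chain of empty triangles. It consists of a fan from $w_1$ over the part of $\partial Q$ on one side of $r$, the triangles $rw_iw_{i+1}$, and a fan from $w_j$ on the other side. The vacant points have $f>f(r)$, so they lie in the chain.

Each common side joins a point of $S_m$ to some $w_i$. By Lemma~\ref{lem:link}, adjacent triangles containing vacant points are linked: one alternative is excluded by $f$, and the other by $w_i\in\partial\Delta$. It remains to see that a triangle without vacant points does not separate two vacant points.

If it is $rw_iw_{i+1}$, then $r$ has height one over $[w_i,w_{i+1}]$, so no segment between vacant points crosses it.

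Let it be a triangle $wr'r''$ of a fan, other than the last one, with $r''$ the farther from $r$. Then it is unimodular, and $f(r'')<f(r')$. By convexity of $Q$, a lattice point $x\ne w$ of a later triangle is $w+\alpha(r'-w)+\beta(r''-w)$ with $\alpha\le0$ and $\alpha+\beta\ge1$. Hence $f(x)\le f(r'')$, and $x$ is not vacant.
\end{proof}

\begin{lem}\label{lem:hidden}
For every vacant $h$, the inessential vectors on $S_m\cup h$ of torque zero take all values in $\Z^2$ at $h$.
\end{lem}
\begin{proof}
Otherwise some surjection $\chi\colon\Z^2\to\Z/p$, with $p$ prime, kills these values. In particular $\chi(a-h)=0$ whenever $a\in K$ and $[h,a]$ is empty.

Choose $a\in K$ closest to $h$ with $\chi(a-h)\ne0$. The points of $A$ strictly between $h$ and $a$ are consecutive lattice points of $K$, starting next to $a$, on which $\chi(\cdot-h)$ vanishes. So there is exactly one, say $x$. Choose affine coordinates with $a=(0,-1)$, $x=(0,0)$, and $h=(0,n)$. Then $p\mid n$, so $n\ge2$.

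The point $x$ is a vertex of a unimodular triangle in $K$, so twists make $b_x$ arbitrary. If $x$ can be moved off $[a,h]$, then $\tw_{ha}$ is inessential, a contradiction.

As $I$ is not collinear, we may assume that some $w\in A$ has abscissa $l\ge2$. Choose $w$ so that the triangle $T=ahw$ contains no other such point. The section of $T$ at abscissa $1$ has length $(n+1)(1-1/l)>1$. If it contains no point of $A$, then $T$ is empty for $A\setminus x$, and $x$ slides to a lattice point inside the section.

Otherwise let $z$ be the highest point of $A$ on the section, and shear so that $z=(1,0)$. The triangle $ahz$ is empty for $A\setminus x$. If $(1,1)\in T$, it is a vacant point of the empty triangle $hzw$. Then $x$ slides to $(0,n-1)$ and jumps to $(1,1)$.

If $(1,1)\notin T$, the top of the section has ordinate at most $1-1/l$. So its bottom has ordinate at most $-n(1-1/l)\le-1$. Thus $z\notin[a,w]$, whence $z\in K$ and $\chi(z-h)=0$. The point $q=(1,-1)\in T$ has $\chi(q-h)\ne0$, so $q\notin K$. If $q\in\Delta^\circ$, it is vacant. By (F2) it lies in an empty triangle with base $[a,z]$, and $x$ jumps to $q$.

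In the remaining case $q\in[a,w]\subset\partial\Delta$. This forces $a=v$, $n=2$, and $w=(2,-1)\in B$. Then $\tw_{hw}-3\tw_{zw}$ is inessential and has torque zero. Its value at $h$ is $w-h=2(z-h)+(0,1)$, which $\chi$ does not kill.
\end{proof}

By Lemma~\ref{lem:hidden} and \eqref{eq:torque}, the component $V(S_m\cup h,b)$ depends only on $h$ and $\Theta=\Theta(b)$. Denote it by $V(h,\Theta)$. Every primitive component is of this form, by Proposition~\ref{prop:same}, the induction hypothesis, and Proposition~\ref{prop:nodes}(3).

Since $b_h$ can be chosen freely, $h$ slides to any vacant point of its triangle. By Lemma~\ref{lem:chain} it can be moved to any vacant $h'$, in particular to $s_g$. Vectors supported at $s_1$ realize all torques, so $(\star)$ gives a constant $c$ with $V(h,\Theta)=V(h',\Theta+c)$ for all $\Theta$. Hence the group of periods of $\Theta\mapsto V(h,\Theta)$ does not depend on $h$.

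This group contains the torque $\det(x-w,w)$ of $\tw_{xw}$, for every $w\in B$ and $x\in I$ with $x-w$ primitive: take $h=x$ if $x$ is vacant. For fixed $w$, these vectors $x-w$ generate $\Z^2$, since $w$ is a vertex of a unimodular triangle in $I\cup w$. So the group contains $d\Z$, and the induction is complete.\qed

\subsection{Collinear interior points, and proof of Theorem~\ref{thm:exc}}\label{sec:pf2}
Let $g\ge2$ and $L=\Z^2$, and choose affine coordinates with $I=\{1,\dots,n\}\times\{0\}$. Each vertex of $\Delta$ off the axis forms a unimodular triangle with $(1,0),(2,0)$, so $\Delta\subset\{|y|\le1\}$.

Twisting towards the rows $y=\pm1$, we keep all vectors of a state horizontal. A state is then given by integers $0=x_0<x_1<\dots<x_g<x_{g+1}=n+1$ and $b_1,\dots,b_g$. An interval $[x_j,x_{j+1}]$ is a \emph{gap} if both endpoints lie in $A$, and an \emph{end interval} otherwise.

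Every primitive component has a state with a gap of length one. This holds for $g=2$ by Proposition~\ref{prop:two}(1), and in general by Propositions~\ref{prop:same} and~\ref{prop:nodes}(3). We use two rules.
\begin{enumerate}
\item[(a)] The point $x_j$ slides by any multiple of $b_j$ within $(x_{j-1},x_{j+1})$. At an endpoint of a unit gap, twists make $b_j$ arbitrary. So a unit gap can be exchanged with an adjacent gap.
\item[(b)] Suppose that a unit gap can be brought next to $x_j$ without displacing $x_j$. Then the component depends on $b_j$ only modulo $2$, and not at all if $\Z^2$ is not exceptional.
\end{enumerate}
To prove (b), we may assume by $(\star)$ that $x_j$ is an endpoint of a unit gap. If the other endpoint is in $B$, the claim is clear. Otherwise take $z^\pm\in B$ on the rows $y=\pm1$, and let $c$ be the sum of their abscissas. Twists towards $z^+$ and $z^-$ change $b_j$ by $c-2x_j$. Doing the same at the other endpoint and twisting along the gap changes $b_j$ by $c-2x_j\pm2$. In the non-exceptional case $c$ can be chosen odd. This proves (b).

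By (a), rule (b) applies to all points of a state with a unit gap. After one endpoint of that gap is displaced, it still applies to the other, since moves are reversible. So the gap can be carried along.

In the non-exceptional case we can therefore gather the points into a block, shift it to $\{1,\dots,g\}$, and make $b=0$. There is a single primitive component, which completes the proof of Theorem~\ref{thm:general}.

\smallskip
\emph{The upper bound.} Let $\Z^2$ be exceptional, with the left end free if $\epsilon\ge1$. For a primitive component, choose a state with a unit gap and with the least number $\kappa$ of even gaps. Then $\kappa\le\min(g-\epsilon,\delta)$, where $\delta=n-g$.

The rules allow us to transfer length $2$ between intervals and to reorder the unit gaps. So we can make the sequence of lengths equal to
\[
(w,2,\dots,2,1,\dots,1)\ \text{ if }\epsilon\le1,\qquad(w,2,\dots,2,1,\dots,1,w')\ \text{ with }w'\in\{1,2\}\ \text{ if }\epsilon=2 .
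\]
Here $w$ is even if $\epsilon=0$ and $\kappa>0$. At each point to the left of the block of unit gaps, $b_j$ is even, since otherwise a slide by one would decrease $\kappa$. Twists along the unit gaps clear the remaining $b_j$, except for $b_g$ when $\epsilon=2$.

If $\epsilon\le1$, we may thus take $b=0$, and $\kappa$ determines the component. If $\epsilon=0$, the gaps sum to $n+1$, so $\kappa\equiv\delta\bmod2$. This gives the first two bounds.

If $\epsilon=2$, the component is determined by $\kappa$, $w'$, and the parity of $b_g$. If $\kappa=\delta$, then $w'=1$.
\begin{itemize}
\item Let $\kappa\ge1$. Move a gap of length $2$ next to $x_g$, without displacing $x_g$. By $(\star)$, for one of the two initial parities $b_g$ is now odd, and $\kappa$ can be decreased. So only the other parity occurs.
\item Let $\kappa=0$, $w'=1$, and $\delta\ge1$. Shift $x_1,\dots,x_{g-1}$ to the left by one. For one of the two parities $x_g$ can follow, which gives a state with $w'=2$.
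\end{itemize}
So $\kappa=0$ contributes at most $3$ components, or $2$ if $\delta=0$. Each $\kappa\ge1$ contributes at most $2$, or $1$ if $\kappa=\delta$. The total is at most $\min(2g-1,2\delta+2)$.

\smallskip
\emph{The lower bound.} Let $n_\pm$ be $n+1$ minus the number of free ends that are roots of $P_\pm$. Then $P_\pm$ accounts for $(n_\pm-o_\pm)/2$ nodes. By \eqref{eq:opos}, the primitive component of genus one has branch partition $\{2,2\}$ or $\{1,3\}$ if $\epsilon=0$, partition $(1,2)$ or $(2,1)$ if $\epsilon=1$, and partition $(1,1)$ if $\epsilon=2$.

For $\epsilon=2$, consider also the state $b=0$ on $\{1,2\}$. By Propositions~\ref{prop:nodes}(2) and~\ref{prop:one}, it is obtained by smoothing two nodes of a rational curve, whose partition is $(0,0)$. It is primitive, so its partition is $(2,2)$.

Smoothing further nodes preserves primitivity. It realizes all pairs of positive integers with $o_++o_-=2g+2-\epsilon$ and
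\[
\begin{array}{ll}
o_\pm\le n+1,\quad o_\pm\equiv n+1\bmod 2&\text{if }\epsilon=0,\\
o_+\le n,\quad o_-\le n+1,\quad o_+\equiv n\bmod 2&\text{if }\epsilon=1,\\
o_+\le n,\quad o_-\le n+1&\text{if }\epsilon=2.
\end{array}
\]
The last line combines the two parities, for which $(n_+,n_-)$ is $(n,n)$ or $(n-1,n+1)$. For $\epsilon=0$ the pairs are $\{g+1\pm\kappa\}$, with $\kappa$ as in the theorem. In the other two cases there are $\min(g,\delta+1)$ and $\min(2g-1,2\delta+2)$ pairs. These numbers match the upper bounds.\qed

\subsection{Proof of Theorem~\ref{thm:closure}}
The first two assertions follow from Lemma~\ref{lem:tame} and Propositions~\ref{prop:states} and~\ref{prop:nodes}(1). If the closure of $V$ contains $V_{0,B}$, then $\rho$ is zero on $g$ disjoint independent vanishing cycles, so $\theta=0$.

Conversely, let $\theta=0$. By Propositions~\ref{prop:same} and~\ref{prop:one}, we may assume that $g=2$ and that $V$ is primitive. Then $V$ has a state with $b=0$. For non-collinear $I$ this follows from \S\ref{sec:pf1}. For collinear $I$ it follows from the normal forms in \S\ref{sec:pf2}, since for $\epsilon=2$ the correlator is the parity of $b_g$. By Proposition~\ref{prop:nodes}(2), the closure of $V$ contains a component of genus one with correlator zero, and Proposition~\ref{prop:one} applies.\qed

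\end{document}
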